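# Lang's conjecture implies uniform boundedness of torsion, isogenies and endomorphisms of abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abramovich and Várilly-Alvarado showed that Lang's conjecture bounds full level-$p^r$ structures on principally polarized abelian varieties of given dimension, for a fixed prime $p$ and a fixed number field. We show that the same conjecture implies the full uniform boundedness conjecture for torsion, in every dimension and uniformly over number fields of bounded degree. It also implies Coleman's conjecture on endomorphism rings, a uniform isogeny theorem, and the Frey–Mazur conjecture in every dimension. The main step is to run Tate's argument for the Tate conjecture along a sequence of varying abelian varieties.

## 1. Introduction

We use Lang's conjecture in the form used in [AVA18].

**Lang's conjecture.** If $X$ is a positive-dimensional variety of general type over a number field $k$, then $X(k)$ is not Zariski dense in $X$.

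We write "ppav" for principally polarized abelian variety, and $G_K$ for the absolute Galois group of $K$.

### Previous results

Assuming Lang's conjecture, Abramovich and Várilly-Alvarado [AVA18, Theorem 1.1] proved the following. Given $g$, a prime $p$ and a number field $K$, there is an $r$ such that no $g$-dimensional ppav over $K$ has full level-$p^r$ structure. Their method gives no bound on torsion points. The best related results known to me are these.

* **Level structures.** By Brunebarbe [B], Lang's conjecture implies that for each $m>12g$ only finitely many $g$-dimensional ppavs over $K$ have full level-$m$ structure. Under Vojta's conjecture, $m$ is bounded in terms of $g$ and $K$ [AVA17].
* **Torsion.** Uniform boundedness is known for elliptic curves (Merel [Me]), for $p$-primary torsion in one-parameter families (Cadoret–Tamagawa [CT]), and over function fields (Looper–Yap [LY]). Gao and Gu [GG] deduce it over number fields from a higher-dimensional Szpiro conjecture.
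* **Elliptic curves.** Turcas [Tu] recently showed that Lang's conjecture implies Serre's uniformity conjecture, and hence a uniform isogeny bound, for non-CM elliptic curves over fields of bounded degree.
* **Coleman's conjecture.** This asserts that only finitely many endomorphism rings occur for abelian varieties of bounded dimension over number fields of bounded degree. Rémond [Ré] showed that it implies uniform bounds for torsion and isogenies. Orr, Skorobogatov and Zarhin [OSZ] derived consequences for K3 surfaces and Brauer groups, and proved it in one-parameter families.

### New results

Say that a $K$-simple abelian variety $A$ has *CM over $K$* if $\operatorname{End}_K(A)\otimes\mathbb Q$ is a field of degree $2\dim A$.

**Theorem 1.** Assume Lang's conjecture. For all $g,d\ge1$ there is a positive integer $c=c(g,d)$ such that the following hold for every number field $K$ with $[K:\mathbb Q]\le d$ and all abelian varieties $A,B$ over $K$ of dimension at most $g$.

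**(a) Torsion.** We have $\#A(K)_{\rm tors}\le c$. If no $K$-simple factor of $A$ has CM over $K$, then $\#A(K^{\rm ab})_{\rm tors}\le c$.

**(b) Coleman's conjecture.** The rings $\operatorname{End}_K(A)$ and $\operatorname{End}_{\bar K}(A)$ belong to a finite set of isomorphism classes depending only on $g$ and $d$.

**(c) Isogenies.** If $A$ and $B$ are $K$-isogenous, there is a $K$-isogeny $A\to B$ of degree at most $c$.

**(d) Galois images.** For every prime $\ell$, the $\mathbb Z_\ell$-algebra generated by $G_K$ in $\operatorname{End}(T_\ell A)$ contains $c$ times the commutant of $\operatorname{End}_K(A)$. If $\ell\nmid c$, then $A[\ell]$ is a semisimple $G_K$-module.

**(e) Frey–Mazur.** For every $m\geq 1$ and every $G_K$-homomorphism $\varphi:A[m]\to B[m]$, the map $c\varphi$ is induced by a $K$-homomorphism $A\to B$. If $A[m]\cong B[m]$ as $G_K$-modules for some $m>c$, then $A$ and $B$ are $K$-isogenous.

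Part (a) strengthens [AVA18, Theorem 1.1] under the same conjecture. One torsion point replaces a full level structure, arbitrary orders replace powers of a fixed prime, and the bound depends on $K$ only through its degree. To my knowledge, none of (a)–(e) was known to follow from Lang's conjecture for $g\ge2$.

For $g=1$, part (d) recovers the main theorem of [Tu]. Indeed, a subgroup of $\mathrm{GL}_2(\mathbb F_\ell)$ not containing $\mathrm{SL}_2(\mathbb F_\ell)$ has a subgroup of index at most $60$ inside a Borel or Cartan subgroup, and such a subgroup does not span $M_2(\mathbb F_\ell)$.

The main results of [OSZ] state that Coleman's conjecture implies each assertion below. Thus (b) gives:

**Corollary 2.** Assume Lang's conjecture, and fix $g$ and $d$. Only finitely many lattices occur as $\mathrm{NS}(X_{\bar K})$ for K3 surfaces $X$ over number fields $K$ of degree at most $d$. The orders of $\mathrm{Br}(X_{\bar K})^{G_K}$ and $\mathrm{Br}(X)/\operatorname{im}\mathrm{Br}(K)$ are bounded for these surfaces. The order of $\mathrm{Br}(A_{\bar K})^{G_K}$ is bounded for $g$-dimensional abelian varieties $A$ over these fields.

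Lang's conjecture enters only through the following counting statement.

> **(P)** For all $g,d$ there is $N(g,d)$ with this property. Let $(A,\lambda)$ be a $g$-dimensional ppav over a number field $K$ of degree at most $d$. Then the ppavs $(B,\mu)$ over $K$ admitting a $K$-isogeny $A\to B$ of odd degree fall into at most $N(g,d)$ $K$-isomorphism classes.

**Theorem 3 (unconditional).** Statement (P) implies (a)–(e).

Section 2 deduces (P) from Lang's conjecture. Counting isogenous ppavs on a Siegel variety of fixed level is also the method of [Tu], which constructs explicit abelian surfaces isogenous to $E\times E$. For elliptic curves, [Tu, §1.7] traces a related bound on the size of isogeny classes to Mazur.

Section 3 is the new step. Tate [Ta] and Zarhin showed how finiteness of an isogeny class produces endomorphisms. We show that a *uniform* bound on its size produces endomorphisms of *bounded norm*, and enough of them to span the endomorphism algebra.

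Section 4 deduces (a)–(e). Its arguments are of a known kind (see [Z], [MW], [Ré], [OSZ]), and we give them in full.

The constants are ineffective, and Lang's conjecture is used in arbitrarily large dimension. Turcas [Tu, §1.4] reports that Alpöge announced a proof of Vojta's conjecture, and with it Lang's, in December 2026, with statements released but not proofs. I have not seen that material and do not use it. Any proof of Lang's conjecture makes Theorem 1 unconditional.

## 2. Lang's conjecture implies (P)

Call a complex scheme of finite type *GeM* (geometrically mordellic) if all its positive-dimensional subvarieties are of general type. We use three published theorems.

**(G1)** [B, Theorem 1.4]. For $n>12g$, the moduli space $\mathcal A_g(n)$ of complex ppavs with symplectic level-$n$ structure is GeM.

**(G2)** [A, Theorem 0.1]. Let $X\to S$ be a smooth projective family of positive-dimensional complex varieties of general type, with $S$ irreducible. Then some fibered power of $X$ over $S$ has a dominant rational map to a positive-dimensional variety of general type.

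**(G3)** [V]. Let $Z\to Z'$ be a surjective morphism of smooth projective complex varieties with connected fibers. If $Z'$ and the general fiber are of general type, then so is $Z$.

A product $Y_1\times Y_2$ of GeM schemes is GeM. To see this, take a smooth projective model of a subvariety and apply (G3) to the Stein factorization of its projection to $Y_1$, after resolving singularities.

The next two lemmas are due to Abramovich and Voloch [AV], following [CHM]. We recall the proofs to show that Lang's conjecture is needed only over number fields.

**Lemma 2.1.** Assume Lang's conjecture. Let $k\subset\mathbb C$ be a number field, and let $f:X\to S$ be a morphism of separated $k$-schemes of finite type whose complex fibers are GeM. Then $\#X_s(k)$ is bounded independently of $s\in S(k)$.

*Proof.* We induct on the maximal fiber dimension $e$, and then on $\dim S$. The case $e\le0$ is clear.

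We may enlarge $k$ and pass to reduced irreducible components of $X$ and $S$. By induction, we may remove a proper closed subset of $S$, or a closed subset of $X$ whose fibers have dimension less than $e$. If $f$ factors through a finite morphism $S'\to S$, we may replace $S$ by $S'$. We may therefore assume that $S$ is geometrically integral and that $f$ is smooth with geometrically integral fibers of dimension $e$.

Let $X^j$ denote the $j$-th fibered power, with $X^0=S$. Apply (G2) to a smooth projective model of $f$ over an open subset of $S$. It shows that some $X^r$ dominates a positive-dimensional variety of general type. By spreading out and specializing, we may take that variety and the map to be defined over a number field, and after enlarging $k$, over $k$. By Lang's conjecture, $X^r(k)$ lies in a proper closed subset $Z_r\subset X^r$.

For $j=r,\dots,1$, let $Z_{j-1}\subset X^{j-1}$ be the complement of the image of $X^j\smallsetminus Z_j$. It is a proper closed subset, because smooth maps are open. Over $X^{j-1}\smallsetminus Z_{j-1}$, the fibers of $Z_j$ are GeM of dimension less than $e$. By induction, the fibers over $k$-points there have at most $N_j$ rational points, for some constant $N_j$.

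Let $s\in S(k)\smallsetminus Z_0$, and let $j\ge1$ be minimal with $X_s(k)^j\subset Z_j$. Choose $x\in X_s(k)^{j-1}$ outside $Z_{j-1}$. Then $X_s(k)$ injects into the fiber of $Z_j$ over $x$, so $\#X_s(k)\le N_j$. The points $s\in Z_0$ are handled by the induction on $\dim S$. ∎

**Lemma 2.2.** Assume Lang's conjecture. Let $Y$ be a quasi-projective $\mathbb Q$-scheme with $Y_{\mathbb C}$ GeM, and let $D\geq1$. Then $\#Y(F)$ is bounded as $F$ ranges over the number fields of degree $D$.

*Proof.* Let $S$ be the space of monic separable polynomials of degree $D$, and let $S'\to S$ be the finite étale cover given by a root. Let $X=\operatorname{Res}_{S'/S}(Y\times S')$ be the Weil restriction. Its complex fibers are isomorphic to $Y_{\mathbb C}^D$, hence GeM. If $s$ is the minimal polynomial of a generator of $F$, then $X_s(\mathbb Q)=Y(F)$. Apply Lemma 2.1. ∎

**Proposition 2.3.** Lang's conjecture implies (P).

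*Proof.* Fix a power $n$ of $2$ with $n>12g$. Let $Y/\mathbb Q$ be the fine moduli scheme of $g$-dimensional ppavs with a basis of their $n$-torsion. Then $Y_{\mathbb C}$ is a finite disjoint union of copies of $\mathcal A_g(n)$, so it is GeM by (G1).

Given $(A,\lambda)$ over $K$, put $F=K(A[n])$ and choose a basis $\alpha$ of $A[n]$. We have $[F:\mathbb Q]\le d\cdot\#\mathrm{GL}_{2g}(\mathbb Z/n)$. By Lemma 2.2, $\#Y(F)$ is bounded in terms of $g$ and $d$.

A ppav $(B,\mu)$ over $K$ with a $K$-isogeny $\pi:A\to B$ of odd degree gives a point $(B,\mu,\pi\alpha)\in Y(F)$. Suppose that $(B',\mu',\pi')$ gives the same point. Then there is an isomorphism $\phi:(B,\mu)_F\to(B',\mu')_F$ with $\phi\pi=\pi'$ on $A[n]$. In particular, $\phi|_{B[n]}$ is $G_K$-equivariant.

Each $G_K$-conjugate of $\phi$ therefore agrees with $\phi$ on $B[n]$. An automorphism of a polarized abelian variety that is trivial on the $n$-torsion, $n\ge3$, is the identity. So $\phi$ is defined over $K$, and the number of classes in (P) is at most $\#Y(F)$. ∎

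It remains to prove Theorem 3. **From now on we assume only (P).**

## 3. Tate's argument along a sequence

Let $(A,\lambda)$ be a ppav over a number field $K$, fix $\bar K\subset\mathbb C$, and put $R=\operatorname{End}_K(A)$. The Rosati involution $\dagger$ preserves $R$, because $\lambda$ is principal. Set
$$\langle u,v\rangle=\operatorname{Tr}\big(u^\dagger v\mid H_1(A(\mathbb C),\mathbb Z)\big)\in\mathbb Z,\qquad \|u\|=\langle u,u\rangle^{1/2}.$$
The involution $\dagger$ is the adjoint for the Euclidean structure that $\lambda$ defines on $H_1(A(\mathbb C),\mathbb R)$. So $\|\cdot\|$ is a Hilbert–Schmidt norm. In particular it is positive definite, $\|uv\|\le\|u\|\|v\|$, and $\|u^\dagger\|=\|u\|$. On each Tate module, $\dagger$ is the adjoint for the Weil pairing.

For any abelian variety, an endomorphism that kills $A[m]$ is divisible by $m$. Thus
$$R/mR\longrightarrow\operatorname{End}(A[m])\quad\text{is injective.}\tag{1}$$

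**Proposition 3.1.** For all $g,d$ there is $b$ with the following property. For every $g$-dimensional ppav $(A,\lambda)$ over a number field $K$ of degree at most $d$, the space $\operatorname{End}_K(A)\otimes\mathbb Q$ is spanned by endomorphisms of norm at most $b$.

*Proof.* Suppose not. Then there are $g$-dimensional ppavs $(A_i,\lambda_i)$ over fields $K_i$ of degree at most $d$, for $i=1,2,\dots$, such that
$$\text{the elements of }R_i=\operatorname{End}_{K_i}(A_i)\text{ of norm}\le i\text{ do not span }R_i\otimes\mathbb Q.\tag{2}$$
Passing to a subsequence, we may assume that all $R_i$ have the same rank $r\le4g^2$.

Fix a nonprincipal ultrafilter on the positive integers. "For almost all $i$" means for all $i$ in some member of the ultrafilter, and $\lim_i$ denotes the limit along it. Every sequence in a compact Hausdorff space has such a limit. A sequence with finitely many values is constant for almost all $i$.

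Let $\ell=5$, and fix $\iota\in\mathbb Z_\ell$ with $\iota^2=-1$. Put $T=\mathbb Z_\ell^{2g}$ and $V=T\otimes\mathbb Q_\ell$, with the standard symplectic form $e$. Choose generators of $\mathbb Z_\ell(1)$ and identifications $T_\ell A_i=T$ that carry the Weil pairing to $e$. Then each $R_i$ is a subring of the compact ring $\operatorname{End}(T)$, and $G_{K_i}$ acts on $T$ commuting with $R_i$. We also write $e$ for the sum form on powers of $V$, and $\dagger$ for the adjoint with respect to $e$.

**Step 1. The ring of bounded endomorphisms.** Let $\mathcal R$ be the ring of sequences $(u_i)\in\prod_iR_i$ with $\sup_i\|u_i\|<\infty$, modulo those that vanish for almost all $i$. It is torsion-free and carries the involution $\dagger$.

For $u,v\in\mathcal R$, the integers $\langle u_i,v_i\rangle$ are bounded, so they take a single value $\langle u,v\rangle$ for almost all $i$. This defines a positive definite form on $\mathcal R$. Comparing Gram determinants gives:

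$(*)$ Finitely many elements of $\mathcal R$ are $\mathbb Z$-linearly independent if and only if their components in $R_i$ are independent for almost all $i$.

In particular $\dim_{\mathbb Q}\mathcal R\otimes\mathbb Q\le r$.

The algebra $\mathcal R\otimes\mathbb Q$ is semisimple. Indeed, $u^\dagger u\neq0$ whenever $u\ne0$. If $u\ne0$ lay in the radical, then $z=u^\dagger u$ would be nonzero, nilpotent and fixed by $\dagger$. But then $z^2=z^\dagger z\neq0$, and inductively $z^{2^k}\ne0$ for all $k$, which is absurd.

The map $(u_i)\mapsto\lim_iu_i$ is a ring homomorphism $\mathcal R\to\operatorname{End}(T)$. Let $E\subset\operatorname{End}(V)$ be the $\mathbb Q_\ell$-span of its image. As a quotient of $\mathcal R\otimes\mathbb Q_\ell$, the algebra $E$ is semisimple, and
$$\dim_{\mathbb Q_\ell}E\le\dim_{\mathbb Q}\mathcal R\otimes\mathbb Q.\tag{3}$$

**Claim.** For *every* sequence $x_i\in R_i$, bounded or not, the limit $x=\lim_ix_i$ lies in $E$.

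The claim implies the proposition. Choose a $\mathbb Z$-basis $x_{1,i},\dots,x_{r,i}$ of each $R_i$. By (1), each basis is linearly independent in $\operatorname{End}(T/\ell T)$. For almost all $i$ it is congruent modulo $\ell$ to the tuple of limits $\lim_ix_{1,i},\dots,\lim_ix_{r,i}$. So these $r$ limits are linearly independent over $\mathbb Q_\ell$.

By the claim, $\dim E\ge r$. By (3), $\mathcal R$ contains $r$ independent elements. By $(*)$, their components span $R_i\otimes\mathbb Q$ for infinitely many $i$. These components have bounded norms, which contradicts (2).

We prove the claim in Steps 2–4.

**Step 2. A Lagrangian attached to $x$.** This step is Zarhin's device. Put $U=T^4=T^2\oplus T^2$. For $v,v'\in T$ define
$$p(v)=(v,xv),\qquad p'(v')=(-x^\dagger v',v'),$$
$$\Theta_x(v,v')=\big(p(v)+p'(v'),\ \iota\,(p(v)-p'(v'))\big)\in U.$$
Let $W=\Theta_x(T^2)$.

The maps $p,p':T\to T^2$ are split injections. The map $(y,y')\mapsto(y+y',\iota(y-y'))$ is an automorphism of $U$, since $2$ and $\iota$ are units. So $W$ is a direct summand of $U$ of rank $4g$, which is half the rank of $U$.

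The submodule $W$ is isotropic. Indeed, $e(p(v),p'(v'))=0$ for all $v,v'$, and for $y,y',z,z'\in T^2$ we have
$$e(y+y',z+z')+\iota^2e(y-y',z-z')=2e(y,z')+2e(y',z).$$

For $j\ge1$ put $L_j=W+\ell^jU$, so that $\bigcap_jL_j=W$. Fix $j$. For almost all $i$ we have $x\equiv x_i$ and $x^\dagger\equiv x_i^\dagger$ modulo $\ell^j$, and hence
$$L_j=\Theta_{x_i}(T^2)+\ell^jU.$$
The map $\Theta_{x_i}$ commutes with $G_{K_i}$. Therefore **for each $j$, the lattice $L_j$ is $G_{K_i}$-stable for almost all $i$.**

**Step 3. There is $u\in M_4(E)$ with $u(V^4)=W\otimes\mathbb Q_\ell$.** Let $X_i=A_i^4$, with the product principal polarization $\nu_i$. Thus $T_\ell X_i=U$.

Fix $j$. For almost all $i$, the group $L_j/\ell^jU$ is a Galois-stable maximal isotropic subgroup of $X_i[\ell^j]$. Let $\pi_{ij}:X_i\to B_{ij}$ be the quotient by it. By descent of polarizations [Mu, §23], $B_{ij}$ has a principal polarization $\mu_{ij}$ over $K_i$ with
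$$\pi_{ij}^*\mu_{ij}=\ell^j\nu_i.$$
Let $f_{ij}:B_{ij}\to X_i$ be the isogeny with $f_{ij}\pi_{ij}=\ell^j$. Then $f_{ij}^*\nu_i=\ell^j\mu_{ij}$, and $f_{ij}$ identifies $T_\ell B_{ij}$ with $L_j$.

Write $j\sim j'$ if $(B_{ij},\mu_{ij})\cong(B_{ij'},\mu_{ij'})$ over $K_i$ for almost all $i$. This is an equivalence relation, and it has at most $N=N(4g,d)$ classes. Indeed, $N+1$ pairwise inequivalent indices would give, for almost all $i$, a collection of $N+1$ pairwise non-isomorphic ppavs. Each receives an isogeny of odd degree from $X_i$, contrary to (P).

Hence some class $J$ is infinite. Fix $j_0\in J$. For $j\in J$ and almost all $i$, choose a $K_i$-isomorphism $\phi_{ij}:(B_{ij_0},\mu_{ij_0})\to(B_{ij},\mu_{ij})$, and put
$$w_{ij}=f_{ij}\,\phi_{ij}\,\pi_{ij_0}\in\operatorname{End}_{K_i}(X_i)=M_4(R_i).$$
For the remaining $i$, put $w_{ij}=0$. For almost all $i$ we have $w_{ij}^*\nu_i=\ell^{j+j_0}\nu_i$, that is,
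$$w_{ij}^\dagger w_{ij}=\ell^{j+j_0}.$$
So the squared norms of the sixteen entries of $w_{ij}$ add up to $8g\,\ell^{j+j_0}$. **This number does not depend on $i$.** Thus $(w_{ij})_i$ is a matrix over $\mathcal R$, and
$$u_j:=\ell^{-j_0}\lim_iw_{ij}\in M_4(E).$$

Under the identifications $T_\ell B_{ij_0}=L_{j_0}$ and $T_\ell B_{ij}=L_j$, the map $\pi_{ij_0}$ is multiplication by $\ell^{j_0}$, and $\phi_{ij}$ is an isomorphism $L_{j_0}\to L_j$. So $\ell^{-j_0}w_{ij}$ maps $L_{j_0}$ onto $L_j$ for almost all $i$. The set of isomorphisms $L_{j_0}\to L_j$ is compact, and therefore
$$u_j(L_{j_0})=L_j.$$

All the $u_j$ lie in the compact set $M_4(E)\cap\operatorname{Hom}(L_{j_0},U)$. Let $u\in M_4(E)$ be the limit of a subsequence, with $j\to\infty$ in $J$. Then $u(L_{j_0})\subset\bigcap_jL_j=W$.

Conversely, any $y\in W$ equals $u_j(z_j)$ for some $z_j\in L_{j_0}$. A further subsequence of the $z_j$ converges to some $z\in L_{j_0}$, and then $y=u(z)$. So $u(L_{j_0})=W$, which completes Step 3.

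**Step 4. Proof that $x\in E$.** The map $V^2\oplus V^2\to V^2$ given by $(y,y')\mapsto y-\iota y'$ sends $\Theta_x(v,v')$ to $2p(v)$. Composing it with $u$ gives a matrix
$$\begin{pmatrix}a_1&a_2&a_3&a_4\\ b_1&b_2&b_3&b_4\end{pmatrix}$$
with entries in $E$, whose image in $V^2$ is the graph of $x$. Hence $b_k=xa_k$ for each $k$, and $\sum_ka_kV=V$.

Since $E$ is semisimple, the right ideal $\sum_ka_kE$ equals $\varepsilon E$ for an idempotent $\varepsilon$. Then $\varepsilon V=V$, so $\varepsilon=1$. Write $1=\sum_ka_kt_k$ with $t_k\in E$. Then $x=\sum_kb_kt_k\in E$. This proves the claim and the proposition. ∎

## 4. Proof of Theorem 3

In this section "bounded" and "a finite list" mean depending only on $g$ and $d$. Each of (a)–(e) remains true when $c$ is replaced by a multiple, so we may treat them separately.

We use the Jordan–Zassenhaus theorem [Rei, Theorem 26.4]. It implies that an order in a semisimple $\mathbb Q$-algebra has only finitely many isomorphism classes of modules that are $\mathbb Z$-free of a given finite rank.

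### 4.1. Proof of (b)

First let $A$ be principally polarized, and let $R=\operatorname{End}_K(A)$ have rank $r$. By Proposition 3.1, $R$ contains $r$ independent vectors of norm at most $b$. A Euclidean lattice of rank $r$ with this property has a basis $u_1,\dots,u_r$ of norm at most $rb$. The integers $\langle u_i,u_j\rangle$ and $\langle u_iu_j,u_k\rangle$ are then bounded, and they determine the multiplication table. So $R$ lies in a finite list.

For arbitrary $A$, the variety $X=(A\times A^\vee)^4$ has a principal polarization over $K$, by Zarhin's trick [Z]. So $R_X=\operatorname{End}_K(X)$ lies in a finite list. Let $\varepsilon\in R_X$ be the projector onto one factor $A$. Then
$$\operatorname{End}_K(A)=\varepsilon R_X\varepsilon=\operatorname{End}_{R_X}(\varepsilon R_X).$$
By Jordan–Zassenhaus the right module $\varepsilon R_X$ lies in a finite list, and hence so does $\operatorname{End}_K(A)$.

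Finally, all endomorphisms of $A_{\bar K}$ are defined over $K(A[3])$ [Si], a field of bounded degree. This proves (b).

For later use, put
$$R=\operatorname{End}_K(A),\qquad H=H_1(A(\mathbb C),\mathbb Z),\qquad R'=\operatorname{End}_R(H).$$
Then $A[m]=H/mH$ and $T_\ell A=H\otimes\mathbb Z_\ell$. By (b) and Jordan–Zassenhaus,
$$\text{the pair }(R,H)\text{ lies in a finite list, up to isomorphism.}\tag{4}$$
The algebra $R'\otimes\mathbb Q$ is semisimple, and its commutant is $R\otimes\mathbb Q$. By (1), the commutant of $R'$ in $\operatorname{End}(H)$ is therefore exactly $R$.

### 4.2. Proof of (c)

Let $A$ and $B$ be $K$-isogenous. Let $\varepsilon_A,\varepsilon_B$ be the two projectors in $O=\operatorname{End}_K(A\times B)$. Then
$$\operatorname{Hom}_K(A,B)=\varepsilon_BO\varepsilon_A=\operatorname{Hom}_O(\varepsilon_AO,\varepsilon_BO).$$
The same holds with $A$ and $B$ exchanged, compatibly with composition.

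The modules $\varepsilon_AO$ and $\varepsilon_BO$ become isomorphic after tensoring with $\mathbb Q$. By (b) and Jordan–Zassenhaus, the triple $(O,\varepsilon_AO,\varepsilon_BO)$ lies in a finite list. For each such triple, choose mutually inverse rational isomorphisms and clear denominators. We obtain a positive integer $c_0=c_0(g,d)$ and $K$-homomorphisms
$$h:A\to B,\qquad f:B\to A,\qquad fh=c_0,\quad hf=c_0.\tag{5}$$
In particular $\deg h\le c_0^{2g}$. This proves (c).

### 4.3. Proof of (d)

**Lemma 4.1.** Put $c_1=c_0(2g^2,d)$. For every $m\geq1$ and every $y\in R'$, the element $c_1y$ acts on $A[m]$ as some element of $\mathbb Z[G_K]$.

*Proof.* Let $X=A^{2\dim A}$. Let $P\in X[m]$ be a point whose coordinates form a basis of $A[m]$, and put $M=\mathbb Z[G_K]P$.

Let $B=X/M$, and let $\pi':B\to X$ be induced by multiplication by $m$. Then $\pi'(B[m])=M$. By (5) there are $h:X\to B$ and $f:B\to X$ with $hf=c_1$. The endomorphism $u=\pi'h$ of $X$ satisfies
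$$c_1M=\pi'hf(B[m])\subset u(X[m])\subset M.$$

The diagonal action of $y$ on $X[m]$ commutes with $u$, because $u$ is a matrix over $R$. So $y$ preserves $u(X[m])$, and this group contains $c_1P$. Hence $c_1yP\in M$, that is, $c_1yP=zP$ for some $z\in\mathbb Z[G_K]$. By the choice of $P$, we get $c_1y=z$ on $A[m]$. ∎

The commutant of $R$ in $\operatorname{End}(T_\ell A)$ is $R'\otimes\mathbb Z_\ell$. The $\mathbb Z_\ell$-algebra generated by $G_K$ is closed in $\operatorname{End}(T_\ell A)$. Taking $m=\ell^j$ in the lemma and letting $j\to\infty$ gives the first assertion of (d).

The form $\operatorname{Tr}_H(yz)$ on $R'$ has nonzero discriminant $\Delta$, which is bounded by (4). If $\ell\nmid\Delta$, then $R'/\ell R'$ is semisimple, since its radical lies in the kernel of this form modulo $\ell$. If also $\ell\nmid c_1$, then $\mathbb F_\ell[G_K]$ and $R'/\ell R'$ have the same image in $\operatorname{End}(A[\ell])$. So $A[\ell]$ is semisimple. This proves (d).

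### 4.4. Proof of (e)

For the first assertion, passing to $A\times B$ reduces us to the case of endomorphisms. Let $y_1,\dots,y_s$ be a basis of $R'$, and define
$$\delta:\operatorname{End}(H)\to\operatorname{End}(H)^s,\qquad \delta(x)=(xy_k-y_kx)_k.$$
Its kernel is $R$. By (4), there is a positive integer $c_2=c_2(g,d)$ that kills the torsion of $\operatorname{coker}\delta$.

Let $x\in\operatorname{End}(H)$ lift a $G_K$-endomorphism of $A[m]$. By Lemma 4.1, $\delta(c_1x)=mz$ for some $z\in\operatorname{End}(H)^s$. The class of $z$ in $\operatorname{coker}\delta$ is torsion, so $c_2z=\delta(x')$ for some $x'\in\operatorname{End}(H)$. Then $c_1c_2x-mx'$ lies in $\ker\delta=R$, and it induces $c_1c_2x$ on $A[m]$. This proves the first assertion.

Now let $\varphi:A[m]\to B[m]$ be a $G_K$-isomorphism, with $m>c$. Then $\dim A=\dim B$. Choose a $K$-homomorphism $f:A\to B$ inducing $c\varphi$. If $\ker f$ had positive dimension, it would contain a point $P$ of exact order $m$. Then $c\varphi(P)=0$ would give $m\mid c$, which is impossible. So $f$ is an isogeny. This proves (e).

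### 4.5. Proof of (a)

By (c), $A$ has a $K$-isogeny of bounded degree to a product of $K$-simple abelian varieties. So we may assume that $A$ is $K$-simple. Then $D=R\otimes\mathbb Q$ is a division algebra, and $R'\otimes\mathbb Q\cong M_t(D^{\rm op})$ with $t=\dim_D(H\otimes\mathbb Q)$. This simple algebra is commutative exactly when $A$ has CM over $K$.

*Suppose that $A$ does not have CM over $K$.* The commutators then generate the unit ideal of $R'\otimes\mathbb Q$. So there is an identity
$$c_3=\sum_ka_k(y_kz_k-z_ky_k)b_k,\qquad a_k,b_k,y_k,z_k\in R',$$
with $c_3$ a positive integer. By (4), we may take $c_3$ bounded.

For any $m$, the group $M=A(K^{\rm ab})[m]$ is $G_K$-stable, and $\mathbb Z[G_K]$ acts on it through a commutative ring. By Lemma 4.1, each of $c_1a_k$, $c_1b_k$, $c_1y_k$, $c_1z_k$ acts on $A[m]$ as an element of $\mathbb Z[G_K]$. Multiplying the identity by $c_1^4$ shows that $c_1^4c_3$ kills $M$. As $m$ is arbitrary,
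$$\#A(K^{\rm ab})_{\rm tors}\le(c_1^4c_3)^{2g}.$$

*Suppose that $A$ has CM over $K$.* By Serre and Tate [ST, Theorem 6 and §2], $A$ has potentially good reduction everywhere, and it has good reduction over $K'=K(A[3])$ at every place not dividing $3$. The degree $d'=[K':\mathbb Q]$ is bounded.

At a place of good reduction above $p$, the prime-to-$p$ torsion of $A(K')$ injects into the group of points of the reduction. Using places above $2$ and $5$ and the Weil bound, we get
$$\#A(K)_{\rm tors}\le(1+2^{d'/2})^{2g}(1+5^{d'/2})^{2g}.$$

This proves (a) and completes the proof of Theorem 3. Together with Proposition 2.3, it proves Theorem 1. ∎
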